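# Hurwitz spaces over simply laced reflection groups, and curves of gonality at least seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** The braid group acts on tuples of reflections in a finite Coxeter group $W$. This action defines both the Nichols algebra containing the nil-Coxeter algebra of $W$ and the Hurwitz spaces of $W$-covers of the line. We prove that if $W$ is simply laced with Coxeter number at least $7$, then these spaces are of general type once there are enough branch points. In particular, for every $d\ge7$ the moduli space of $d$-gonal curves of large genus is of general type, whereas for $d\le5$ it is classically unirational in every genus. The proof obtains effective divisors from isomonodromic tau functions of Temperley–Lieb modules.

## 1. Introduction and main results

*All varieties are complex. $W$ is a finite irreducible simply laced Coxeter group, with reflection representation $V$, set of reflections $T$ and Coxeter number $h$. The symbol $\equiv$ denotes numerical equivalence.*

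Bhattacharya and Khare [BK] determine which nil-Hecke quotients of a braid monoid algebra are finite-dimensional. They place this among several classification problems, one of which concerns Nichols algebras. For the Nichols algebra $\mathfrak B_W$ on $T$, which contains the nil-Coxeter algebra [Ba], the answer was completed recently: it is finite-dimensional exactly when $h\le5$ [AAH, CM].

The algebra $\mathfrak B_W$ is built from the action of the braid group on tuples of reflections. The same action defines algebraic varieties. The corresponding question for them, whether they can be described by free parameters, is much older, and it is the subject of this paper.

**Definition 1.1.** Consider tuples $(t_1,\dots,t_m)\in T^m$ that generate $W$ and have product $1$, up to simultaneous conjugation. The half twist $\sigma_i$ replaces $(t_i,t_{i+1})$ by $(t_it_{i+1}t_i,t_i)$. This action defines a finite covering of the space of $m$ unordered points of $\mathbb P^1$. Its quotient by $PGL_2$ is the *Hurwitz space* $\mathcal H_m(W)$.

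For $W=S_d$ and $m=2g+2d-2$, this is the classical space $\mathcal H_{g,d}$ of simply branched covers of degree $d$ and genus $g$.

### 1.1. The classification

By work of Petri, Segre and Arbarello–Cornalba, $\mathcal H_{g,d}$ is unirational for $d\le5$ and all $g$; see [AC]. Geiß [Ge] proved unirationality for $d=6$ in a range of genera ending at $45$. When $2d\ge g+2$ the space dominates $\mathcal M_g$, so it is not unirational for large $g$ [HM]. Farkas and Mullane [FM] studied the canonical class when the branch points are ordered, and [ST] surveys the known cases. To our knowledge, there was no fixed $d$ for which unirationality had been disproved for infinitely many $g$.

**Theorem A.** *For each $d\ge7$, the space $\mathcal H_{g,d}$ is of general type for all sufficiently large $g$. So is the locus of $d$-gonal curves in $\mathcal M_g$. In particular, neither is unirational or uniruled.*

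This is the type $A$ case of our main result.

**Theorem B.** *If $h\ge7$, then every component of $\mathcal H_m(W)$ is of general type for all sufficiently large $m$.*

Type $D_5$ gives a contrast with the unirationality of the pentagonal locus.

**Corollary 1.2.** *For large $g$, every component of the moduli space of connected étale double covers of pentagonal curves of genus $g$ is of general type.*

| $W$ | $h$ | $\dim\mathfrak B_W$ | $\mathcal H_m(W)$ for large $m$ |
|---|---|---|---|
| $A_1,\dots,A_4$ | $\le5$ | finite | unirational (classical) |
| $A_5,\ D_4$ | $6$ | infinite | not decided here |
| $A_n\,(n\ge6),\ D_n\,(n\ge5),\ E_6,E_7,E_8$ | $\ge7$ | infinite | general type (Theorem B) |

**Remark 1.3.** The bound on $m$ is effective, but we have not tried to make it small. Proposition 2.1 shows that our method stops exactly at $h=6$.

### 1.2. Effective divisors and a criterion for general type

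As in [HM], the proof has two parts: producing effective divisors, and controlling singularities.

Ordering the branch points gives a finite étale cover of $M_{0,m}$. Let $\widetilde H$ be the normalization of $\overline M_{0,m}$ in this cover, and put $\overline H=\widetilde H/S_m$. Let $\Delta_S\subset\overline M_{0,m}$ be the divisor where the points of $S$ collide, with local equation $\epsilon_S$. We take $k=|S|\le m/2$ and count each divisor once. Write $\psi=\sum\psi_i$ for the sum of the cotangent classes, and $\kappa=K_{\overline M_{0,m}}+\sum\Delta_S$. We use the standard facts [KM] that $\kappa$ is ample and
$$\psi\equiv\sum_S\frac{k(m-k)}{m-1}\Delta_S,\qquad \kappa\equiv\psi-\sum_S\Delta_S.\tag{1.1}$$
We keep these symbols for their pullbacks.

Locally, $\widetilde H$ is a finite quotient of a polydisc obtained by extracting roots of the $\epsilon_S$. Hence it is $\mathbb Q$-factorial, and has one local branch over each $\Delta_S$.

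A prime divisor $D$ over $\Delta_S$ has *size* $k$. It has a *local tuple* of $k$ reflections, defined up to braids and conjugation. Multiplicities along $D$ are normalized so that $\epsilon_S$ has order $1$. If the local tuple is a pair $(t,t')$, we write $e\in\{1,2,3\}$ for the order of $tt'$.

Let $\rho$ be an irreducible unitary representation of $W$, of dimension $r>1$ and character $\chi$. Put $\xi=\chi(t)/r$ and
$$\alpha_t=\tfrac14(\xi-\rho(t)),\qquad u_\rho=\operatorname{tr}\alpha_t^2>0,\qquad 
\Gamma_\rho(t,t')=\frac{\operatorname{tr}\alpha_t\alpha_{t'}}{u_\rho}=\frac{\chi(tt')/r-\xi^2}{1-\xi^2}.$$

**Theorem C.** *There is a constant $C_\rho$, independent of $m$, and an $S_m$-invariant effective $\mathbb Q$-divisor $\Theta_\rho\equiv(\frac12u_\rho+C_\rho/m)\psi$ on $\widetilde H$ with the following property. Along a boundary divisor with local pair $(t,t')$, its multiplicity is at least*
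$$\Big(1-\frac2m\Big)u_\rho\cdot\begin{cases}1+\Gamma_\rho(t,t')&\text{if } e\le2,\\ \big(22+32\,\Gamma_\rho(t,t')\big)/27&\text{if } e=3.\end{cases}$$

**Theorem D.** *Let $m\ge126$. Suppose $\Xi\equiv\lambda\kappa$ is an $S_m$-invariant effective $\mathbb Q$-divisor on $\widetilde H$, with $\lambda<1$. Suppose its boundary multiplicities satisfy $\ell_D\ge2/e$ in size $2$, and $\ell_D\ge k/5$ in each size $k\ge5$. Then every component of $\mathcal H_m(W)$ is of general type.*

### Organization

Section 2 discusses related work and selects the representations. Sections 3 and 4 prove Theorems C and D. Section 5 deduces the remaining results.

## 2. Nichols algebras, other connections, and Temperley–Lieb modules

Kapranov and Schechtman [KS] relate Nichols algebras to the intersection cohomology of Hurwitz spaces. Chang [Ch] used this to link the finite-dimensional algebras over $S_3,S_4,S_5$ to the parametrizations of covers of those degrees, and asked what finite-dimensionality means geometrically. Theorem B shows that, for $h\ne6$, it coincides with unirationality for large $m$. Our proofs use no results about Nichols algebras.

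The divisors $\Theta_\rho$ generalize the Maroni and syzygy divisors [DP]. The bundles attached to representations of $S_d$ are studied in [CVZ]. Tau functions were used to find relations among divisor classes on Hurwitz spaces in [KKZ].

A last connection supplies our representations. Call $\rho$ a *Temperley–Lieb module* if no subgroup $\langle t,t'\rangle\cong S_3$ has a sign constituent in $\rho$. These are the modules over the Temperley–Lieb quotient of $\mathbb CW$, whose graded version is the nil-Hecke algebra with $k=3$ in [BK]. For them $1-3\xi+2\chi(tt')/r=0$ when $e=3$, so
$$\Gamma_\rho(t,t')=\frac{2\xi-1}{2(1+\xi)}\qquad(e=3).\tag{2.1}$$

**Proposition 2.1.** *We have $h\ge7$ if and only if some rational convex combination $\Gamma$ of the functions $\Gamma_\rho$ satisfies*
$$\Gamma(t,t')>0\ \text{ for } e=2,\qquad \Gamma(t,t')>-\tfrac18\ \text{ for } e=3.\tag{2.2}$$

*Proof.* By Schur's lemma $\sum_t\alpha_t=0$. Hence
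$$\sum_{t'\in T}\Gamma(t,t')=0,\qquad \Gamma(t,t)=1.\tag{2.3}$$
Exactly $2h-4$ reflections fail to commute with $t$. So (2.2) forces $2h-4>8$. Conversely, let $h\ge7$.

*Types $A$ and $E$.* For each $e$, the products $tt'$ form one conjugacy class. Write $\Gamma_e$ for the value of $\Gamma$ there. By (2.3), condition (2.2) says
$$-\tfrac18<\Gamma_3<-\tfrac1{2h-4}.$$
The reflection representation in rank $n$ has $\Gamma_3=\frac{n-4}{4(n-1)}\ge0$. It therefore suffices to find one $\rho$ with $\Gamma_3<-1/(2h-4)$.

For $S_d$, take the partition $(\lceil d/2\rceil,\lfloor d/2\rfloor)$. The content formula gives $\xi=\frac{a-2}{2a-1}$ for $d=2a$, and $\xi=\frac{a-1}{2a+1}$ for $d=2a+1$. By (2.1), $\Gamma_3$ is $-1/(d-2)$ or $-1/(d-1)$, as required.

For $E_6,E_7,E_8$, take the characters $\phi_{15,4},\phi_{15,7},\phi_{50,8}$ [GP]. Their values at $1$, at $t$, and at $tt'$ with $e=3$ are $(15,5,0)$, $(15,5,0)$ and $(50,20,5)$. Thus $\Gamma_3=-\frac18,-\frac18,-\frac1{14}$, while $2h-4=20,32,56$.

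*Type $D_n$.* Commuting pairs have either disjoint or equal supports, with values $\Gamma_2$ and $\Gamma_2'$ respectively. Representations that factor through $S_n$ have $\Gamma_2'=1$. This settles $n\ge7$.

For $D_5$, let $U$ be the span of the squarefree quadratic monomials. For $D_6$, let $U$ be either irreducible half of the span of the squarefree cubic monomials. Counting fixed monomials with signs gives the first row below; the other rows come from $S_5$ and $S_6$.

| $\rho$ | $\Gamma_2$ | $\Gamma_2'$ | $\Gamma_3$ |
|---|---|---|---|
| $U$ | $1/21$ | $-3/7$ | $-1/14$ |
| $(3,2)$ | $1/6$ | $1$ | $-1/4$ |
| $(4,1)$ | $-1/3$ | $1$ | $0$ |
| $(4,2)$ | $0$ | $1$ | $-1/8$ |

For $D_5$, give $U,(3,2),(4,1)$ the weights $\frac23,\frac29,\frac19$. For $D_6$, give $U,(4,2)$ the weights $\frac23,\frac13$. Both combinations satisfy (2.2). ∎

All the representations used here are Temperley–Lieb modules.

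## 3. Proof of Theorem C: divisors from tau functions

**Step 1: a trivial bundle.** Take a unitary local system of rank $r$ with finite monodromy on $\mathbb P^1\setminus\{z_1,\dots,z_m\}$, where $z_i\in\mathbb C$. An *exponent* at $z_i$ is a Hermitian operator $\alpha_i$ such that $\exp(2\pi\mathrm i\alpha_i)$ is the local monodromy.

A choice of exponents defines a bundle $\mathcal E$ on $\mathbb P^1$, of degree $-\sum\operatorname{tr}\alpha_i$. Its sections are the multivalued holomorphic vector functions with the given monodromy that have the form $(x-z_i)^{\alpha_i}\cdot(\text{holomorphic})$ near $z_i$. Moving the $z_i$ with fixed monodromy and exponents gives a family of bundles. It carries a flat connection, logarithmic along the divisors $x=z_i$.

**Lemma 3.1.** *Fix a component of $\widetilde H$ and an index $j$. Use the local system given by $\rho$, with $\alpha_i=\frac14(1-\rho(t_i))$ for $i\ne j$. At some point of this component there is an exponent $\alpha_j$, with eigenvalues in $[0,r^2]$, for which $\mathcal E\cong\mathcal O(b)^r$ for some $b$.*

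The two halves of the proof follow ideas of Landesman–Litt [LL] and of Plemelj, respectively.

*Proof.* First take $\alpha_j=\frac14(1-\rho(t_j))$ as well, and work on an open set where the splitting type is constant. Suppose two consecutive Harder–Narasimhan slopes differ by at least $2$, and let $\mathcal F\subset\mathcal E$ be the corresponding subbundle in the family. On each fibre, $\mathcal G=\mathcal Hom(\mathcal F,\mathcal E/\mathcal F)$ is a sum of line bundles of degree at most $-2$.

The second fundamental form of $\mathcal F$ is a logarithmic $1$-form with values in $\mathcal G$. On a fibre, its $dz_i$-component is a section of $\mathcal G(z_i)$, so it vanishes. Hence the residue along $x=z_i$ vanishes for every $i$. The $dx$-component is then a section of $\mathcal G(-2)$, so it vanishes too. Thus $\mathcal F$ is flat, contradicting the irreducibility of $\rho$. The slopes therefore lie in an interval of length $r-1$.

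Fix a fibre and an orthonormal eigenbasis of $\alpha_j$. Raising one eigenvalue by $1$ replaces $\mathcal E$ by the kernel of a coordinate functional at $z_j$. Choose a functional that is nonzero on the subbundle of largest slope. This lowers one largest entry of the splitting type by $1$. After at most $r(r-1)$ such steps, all entries are equal. ∎

Now multiply all sections by $\prod(x-z_i)^{-\operatorname{tr}\alpha_i/r}$. This introduces no monodromy at infinity, since $\sum\operatorname{tr}\alpha_i/r=-b$. The new exponents are traceless, and the new bundle is trivial at our chosen point. We keep the notation $\alpha_i,\mathcal E$, so that $\alpha_i=\alpha_{t_i}$ for $i\neq j$. Put $\mu_i=\frac12\operatorname{tr}\alpha_i^2$. Then $\mu_i=u_\rho/2$ for $i\ne j$, and $\mu_j$ is bounded in terms of $r$.

**Step 2: the tau function.** Where $\mathcal E$ is trivial, a global frame $Y$ gives
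$$A=Y^{-1}Y'=\sum_i\frac{A_i}{x-z_i},\qquad\sum A_i=0,$$
with $A_i$ conjugate to $\alpha_i$. We use the following theorem of Jimbo–Miwa–Ueno and Malgrange [JMU, Ma]. *On the universal cover of the configuration space there is a holomorphic function $\tau$, vanishing exactly where $\mathcal E$ is nontrivial, such that*
$$d\log\tau=\sum_{i<l}\operatorname{tr}(A_iA_l)\,d\log(z_i-z_l).\tag{3.1}$$

Under a Möbius map $f$, the difference $z_i-z_l$ is multiplied by $\sqrt{f'(z_i)f'(z_l)}$. Also $\sum_{l\ne i}\operatorname{tr}A_iA_l=-2\mu_i$. Hence, up to a constant factor, the expression
$$\vartheta=\tau\prod(dz_i)^{\mu_i}$$
is independent of the coordinate and descends modulo $PGL_2$.

The form (3.1) is single-valued on the finite cover $Z$ of $M_{0,m}$ that records the tuple together with $\alpha_j$. So $\vartheta$ is a multivalued holomorphic section on $Z$, whose branches differ by constant factors.

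**Step 3: behaviour at the boundary.** The next lemma is a form of results of Widom and Malgrange [Wi, Ma]; see also [CGL]. Primes denote derivatives in $x$, and integrals are over the unit circle.

**Lemma 3.2.** *Let $J(x,s)\in GL_r(\mathbb C)$ be holomorphic for $x$ near the unit circle and $s$ in a disc. Suppose that for generic $s$ we have $J=J_-J_+$, with $J_+$ holomorphic and invertible inside the circle, and $J_-$ outside it, including infinity. Then*
$$\frac1{2\pi\mathrm i}\oint\operatorname{tr}\big(J_+^{-1}J_+'\,J^{-1}\partial_sJ\big)\,dx=\partial_s\log F(s)$$
*for a function $F$ holomorphic on the whole disc.*

*Proof.* Let $\Pi$ be the projection onto the Hardy space, let $\mathsf T(f)=\Pi f\Pi$ be the Toeplitz operator, and put $R=J^{-1}\partial_sJ$. For generic $s$ we have $\mathsf T(J)^{-1}=J_+^{-1}\Pi J_-^{-1}$. Therefore, on the Hardy space,
$$\mathsf T(J)^{-1}\partial_s\mathsf T(J)-\mathsf T(R)=(J_+^{-1}\Pi J_+-\Pi)R.$$
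The operator in parentheses takes values in the Hardy space, and has the smooth kernel
$$\frac{J_+(x)^{-1}J_+(y)-1}{2\pi\mathrm i\,(y-x)}.$$
So the trace of the left side is the stated integral.

The operators $\mathsf T(J)$ are Fredholm of index zero. Choose an invertible $Q(0)$ with $\mathsf T(J)Q-1$ of trace class at $s=0$, and solve $\partial_sQ=-\mathsf T(R)Q$. The derivative of $\mathsf T(J)Q$ is $(\mathsf T(JR)-\mathsf T(J)\mathsf T(R))Q$, which is of trace class. Thus $F=\det(\mathsf T(J)Q)$ is holomorphic and has the required logarithmic derivative. ∎

Suppose the points of $S$ lie inside the unit circle and the others outside. Keep only the points of $S$, and consider the sections over $\mathbb C$ of polynomial growth. They form a free $\mathbb C[x]$-module, and any basis gives a frame $\Phi$. The function $\det\Phi$ is single-valued, invertible and of polynomial growth, so it is constant.

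At infinity, the columns of $\Phi$ have leading terms $x^{b_a}c_a$, where $b_a\in\mathbb Q$ and $c_a$ is an eigenvector of the monodromy. Necessarily $\sum b_a\ge0$. Choose a basis minimizing $\sum b_a$.

The $c_a$ are then independent. Otherwise there would be a relation among those whose $b_a$ are congruent modulo $\mathbb Z$, and we could lower the largest exponent involved. So for some $N$,
$$\Phi(x)=\Big(C_0+\sum_{n\ge1}C_nx^{-n/N}\Big)x^\beta,\qquad \beta=\operatorname{diag}(b_a),\quad\operatorname{tr}\beta=0,\quad\det C_0\ne0.\tag{3.2}$$

**Lemma 3.3.** *Replace $z_i$ by $\epsilon z_i$ for $i\in S$. Then*
$$\epsilon^{\sum_{i\in S}\mu_i}\,\tau=\epsilon^{\frac12\operatorname{tr}\beta^2}\cdot\big(\text{a holomorphic function of }\epsilon^{1/N}\text{ near }0\big).$$

*Proof.* We may assume $\tau$ is not identically zero on this line. The matrix $\Phi_\epsilon(x)=\Phi(x/\epsilon)\epsilon^\beta$ is a frame over the unit disc. By (3.2), near the circle it is holomorphic in $s=\epsilon^{1/N}$, and equals $C_0x^\beta$ at $s=0$.

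Let $\Psi$ be a frame over the exterior, independent of $\epsilon$, and put $J=\Psi^{-1}\Phi_\epsilon$. This is single-valued in $x$. When $\mathcal E$ is trivial, $J=J_-J_+$ and $Y=\Phi_\epsilon J_+^{-1}=\Psi J_-$.

Put $B=\Phi_\epsilon^{-1}\Phi_\epsilon'$ and $K=J_+^{-1}J_+'$. Then
$$A=J_+(B-K)J_+^{-1},\qquad J^{-1}\epsilon\partial_\epsilon J=\beta-xB.$$
Use (3.1), the residue theorem, and the fact that $K$ is holomorphic in the disc:
$$\begin{aligned}\epsilon\partial_\epsilon\log\tau+\sum_{i\in S}\mu_i
&=\frac1{4\pi\mathrm i}\oint x\operatorname{tr}A^2\,dx\\
&=\frac1{4\pi\mathrm i}\oint x\operatorname{tr}B^2\,dx+\frac1{2\pi\mathrm i}\oint\operatorname{tr}\big(KJ^{-1}\epsilon\partial_\epsilon J\big)\,dx.\end{aligned}$$
The first term is holomorphic in $s$, with value $\frac12\operatorname{tr}\beta^2$ at $0$. The second is $\epsilon\partial_\epsilon\log F$ by Lemma 3.2. Integrating gives the result. ∎

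Near $\Delta_S$, the cotangent line at $z_i$, for $i\in S$, is generated by $dz_i/\epsilon$. Expand $\vartheta$ in a Laurent series in a root of $\epsilon$, times the power of $\epsilon$ that accounts for its multiplier. Lemma 3.3 shows that the exponents occurring are rational and at least
$$\tfrac12\operatorname{tr}\beta^2\ge0.$$
This holds at every boundary divisor, because the $b_a$ are real.

In particular, the local multipliers are roots of unity. A power of $\vartheta$ therefore extends to the normalization of $\overline M_{0,m}$ in $Z$, as a holomorphic section of a product of cotangent lines twisted by a flat line bundle. Consequently
$$\operatorname{div}\vartheta\ \text{ is effective},\qquad \operatorname{div}\vartheta\equiv\sum\mu_i\psi_i.\tag{3.3}$$

**Step 4: pairs.** Let $S$ be a pair not containing $j$, with reflections $t,t'$. Write $u=u_\rho$ and $\Gamma=\Gamma_\rho(t,t')$. We compute $\beta$ on each irreducible constituent for $\langle t,t'\rangle$. We may do so before the scalar twist, which only subtracts the overall mean eigenvalue.

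On a one-dimensional constituent, the exponent at infinity is the sum of the two exponents. So for $e\le2$,
$$\tfrac12\operatorname{tr}\beta^2=\tfrac12\operatorname{tr}(\alpha_t+\alpha_{t'})^2=u(1+\Gamma).$$

For $e=3$, consider a two-dimensional constituent. Its exponents at infinity have sum $1$ and are congruent to $\pm\frac13$ modulo $\mathbb Z$. They are nonnegative by the maximum principle, since sections are bounded near the $z_i$. So they are $\frac13,\frac23$. The sum of the two local exponents, on the other hand, has eigenvalues $\frac14,\frac34$.

Each such constituent therefore changes the preceding value by $\frac12(\frac59-\frac58)=-\frac5{144}$. Each also contributes $\frac3{16}$ to $\frac12\operatorname{tr}(\alpha_t-\alpha_{t'})^2=u(1-\Gamma)$, to which the other constituents contribute nothing. Hence
$$\tfrac12\operatorname{tr}\beta^2=u(1+\Gamma)-\tfrac5{27}u(1-\Gamma)=\frac{u(22+32\Gamma)}{27}.$$

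**Step 5: averaging.** Push (3.3) forward to the chosen component of $\widetilde H$ and divide by the degree. Add an effective multiple of $\psi_j$ to reach the class $\frac12u_\rho\psi+C_\rho\psi_j$, with $C_\rho$ independent of $m$, of $j$ and of the component.

Do this on every component, then average over $j$ and over $S_m$. At a divisor of size $2$, the bound of Step 4 applies for $m-2$ values of $j$, and the other two contribute nonnegatively. This proves Theorem C. ∎

## 4. Proof of Theorem D: the singularities

**Step 1: sizes three and four.** We claim that
$$\ell_D\ge1\ \text{ in every size }k\ge3,\tag{4.1}$$
and that $\ell_D\ge2$ when $k=3$ and the roots of the local tuple are linearly dependent.

Only $k=3,4$ need proof. Configurations of $k$ points of $\mathbb C$, not all equal, form a projective space $\mathbb P^{k-2}$ modulo affine maps. A general line in it gives a curve $C\subset\Delta_S$ on which the other component is fixed. This curve meets each of the $\binom k2$ pair divisors inside $S$ once, and
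$$\Delta_S\cdot C=-1,\qquad \kappa\cdot C=\tbinom k2-k+1.$$
Its lifts cover $D$. Intersecting a general lift with $\Xi$ and dividing by its degree gives
$$\tbinom k2-k+1\ \ge\ -\ell_D+\tbinom k2\,\bar\ell,$$
where $\bar\ell$ is the average multiplicity of the pair divisors met. Since $\bar\ell\ge\frac23$, we obtain (4.1).

For $k=3$ it remains to see that $\bar\ell\ge1$ when the roots are dependent. This is clear if the local group is abelian. Otherwise the local group is $S_3$. The eight generating triples with a given product form one braid orbit. They also form one pure braid orbit, since each $\sigma_i^3$ acts trivially on them. Two of the eight have $t_1=t_2$. So $\bar\ell\ge\frac14\cdot2+\frac34\cdot\frac23=1$.

**Step 2: the inequality to be proved.** Let $f:X\to\overline H$ be a resolution of a component. Both $\kappa$ and $\Xi$ descend to $\overline H$. Write
$$K_X=f^*\kappa+\sum_E(a_E-1)E,$$
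where $a_E$ is the order along $E$, relative to a logarithmic volume form, of a local generator of $\kappa$. Since $(1-\lambda)f^*\kappa$ is big, it suffices to prove
$$a_E+\operatorname{ord}_E f^*\Xi\ge1\tag{4.2}$$
for every prime divisor $E$ on $X$.

Let $s$ be a local equation of $E$ at a general point. After extracting a root of $s$, the branch points can be ordered, and we obtain a map to $\overline M_{0,m}$. Let $P$ be the stable curve at the chosen point. A loop around $s=0$ induces an automorphism $\pi$ of $P$ that permutes the marked points. Each node of $P$ has a *depth* $\delta=\operatorname{ord}_s\epsilon_S>0$ and determines a boundary multiplicity $\ell$.

Let $\Lambda$ be the logarithmic cotangent space of $\overline M_{0,m}$ at $P$. Write the eigenvalues of $\pi$ on $\Lambda$ as $\exp(2\pi\mathrm i\theta)$ with $0\le\theta<1$. As in the Reid–Tai criterion, let $\operatorname{age}(\pi)$ be the sum of the $\theta$. A logarithmic eigenform with exponent $\theta$ pulls back to $s^\theta$ times a logarithmic form. Taking a wedge product of eigenforms gives $a_E\ge\operatorname{age}(\pi)$.

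Suppose that (4.2) fails. Then
$$\operatorname{age}(\pi)+\sum_{\text{nodes}}\ell\delta<1.\tag{4.3}$$
All the terms are nonnegative. We will reach a contradiction.

**Step 3: rotating components.** Suppose $\pi$ preserves a component of $P$ and rotates it with order $n>1$. Let $M$ be the number of marked points on the branches at its non-fixed special points. Here a marked special point counts as a branch with one point, and $M\ge n$. We claim
$$\operatorname{age}(\pi)\ge\frac{M(n-1)}{2n}-c,\tag{4.4}$$
where $c=0$, $\frac{n-1}n$ or $1$ according as two, one or none of the two fixed points of the rotation are special.

Indeed, $\Lambda$ is an extension of the permutation representation on the nodes by the cotangent spaces to the moduli of the components. The moduli of one component have as tangent space the sum of the tangent lines at its special points, modulo $\mathfrak{sl}_2$.

A branch with $q$ marked points accounts for $q$ dimensions, counting its position. The non-fixed branches thus give a representation of dimension $M$ induced from $\langle\pi^n\rangle$. Its age is at least $M(n-1)/(2n)$. We subtract $\mathfrak{sl}_2$, whose two nontrivial eigenvalues have exponents with sum $1$. Each special fixed point cancels one of these. This proves (4.4), and the same count applies to the dual representation.

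By (4.3) and (4.4), $n\le4$ and $M\le7$. If $\pi$ preserves both components at a node, then $\exp(2\pi\mathrm i\delta)$ is the product of the two rotation factors, up to inversion. Thus $\delta\ge\frac1{12}$. Since $\ell\ge k/5$ for $k\ge5$, such a node has size less than $60$.

**Step 4: the central component is fixed.** Either $P$ has a unique node dividing the marked points equally, or it has a unique component $P_0$ all of whose branches carry fewer than $m/2$ points.

In the first case, $\pi$ cannot preserve the two halves, because $m/2\ge60$. If it exchanges them, its age is at least $\frac12(m/2-2)>1$. So we are in the second case. If $\pi$ rotated $P_0$, then $m\le7+2\cdot59=125$. Hence $\pi$ fixes $P_0$ pointwise.

Call the branches at the nodes of $P_0$ *clusters*. If there are none, then $\pi=1$ and $X$ maps locally to $M_{0,m}$. In that case $a_E\ge1$, contrary to assumption.

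Consider a cluster of size $k\ge3$. Its first component is rotated with order $n$, the denominator of the depth $\delta$ of its attaching node. By (4.1), $\ell\delta\ge1/n$, so $n>1$. The attaching node is one fixed point of the rotation.

If the other fixed point is special, (4.4) gives age at least $\frac{n-1}2\ge1-\frac1n$. If it is not, then $M=k$ and the age is at least $(\frac k2-1)(1-\frac1n)$. Thus (4.3) forces $k=n=3$ and $\delta=\frac13$. Such a cluster contributes at least $\frac13+\frac\ell3\ge\frac23$ to (4.3).

A cluster of size $2$ has $2\delta\in\mathbb Z$ and contributes at least $2\delta/e\ge\frac13$. Only the following possibilities remain:

1. one cluster, of size $3$, with $\delta=\frac13$ and $\ell<2$;
2. one pair, with $e=2$ and $\delta=\frac12$;
3. one pair, with $e=3$ and $\delta\in\{\frac12,1\}$;
4. two pairs, with $e=3$ and $e=2$, both with $\delta=\frac12$;
5. two pairs, both with $e=3$ and $\delta=\frac12$.

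**Step 5: excluding these cases.** Contract the clusters. This gives a $\mathbb P^1$-bundle over the ramified disc, on whose central fibre the deck transformation acts trivially. It therefore descends to the $s$-disc.

As $s$ circles $0$, the branch points move by a braid supported in small discs around the clusters. On a pair this braid is $\sigma_1^{2\delta}$, and in case 1 it is the rotation $\sigma_1\sigma_2$, for suitable paths and orientation. The cover returns to an isomorphic cover. So the braid acts on the whole tuple as conjugation by some $\gamma\in W$.

List the clusters first, and let $w$ be the product of their reflections. Then $w$ lies in the group $W_0$ generated by the remaining reflections. Each of those commutes with $\gamma$, so $\gamma$ sends its root to plus or minus itself. Therefore
$$\gamma^2\text{ fixes }(w-1)V\text{ pointwise}.\tag{4.5}$$

*Case 1.* Since $\ell<2$, Step 1 shows that the three roots are independent. Their span is then $(w-1)V$. By (4.5), the square of the rotation fixes $(t_1,t_2,t_3)$. Its third entry is $t_1t_2t_1$, so $t_3=t_1t_2t_1$. This contradicts independence.

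*Case 2.* Here $\gamma$ exchanges $t$ and $t'$. By Steinberg's theorem, $w=tt'$ is a product of reflections of $W_0$ whose roots lie in $(w-1)V$. The only reflections with roots in that plane are $t$ and $t'$. So both lie in $W_0$ and commute with $\gamma$, a contradiction.

In the remaining cases, let $w_i$ be the product of the $i$th pair, and let $V_i$ be the plane of its roots. For $e=3$, the half twist acts on the pair as conjugation by $w_i^{-1}$. Hence $\gamma$ acts on $V_i$ as $\pm w_i^{-2\delta}$, and neither $\gamma^2$ nor $\gamma^4$ fixes a nonzero vector of $V_i$.

*Case 3.* This contradicts (4.5) directly.

*Case 4.* Let the first pair have $e=3$. The element $\gamma^4$ is trivial on $V_2$ and on $(w-1)V$, so both are orthogonal to $V_1$. Thus $w$ and $w_2$ act trivially on $V_1$. Then so does $w_1$, which is false.

*Case 5.* The element $\gamma^2$ fixes no nonzero vector of $V_1+V_2$, which contains $(w-1)V$. Thus $w=1$, so $w_2=w_1^{-1}$ and $V_1=V_2$. On this plane $\gamma^2$ equals both $w_1^{-2}$ and $w_1^2$. This is impossible, since $w_1$ has order $3$.

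This proves (4.2), and with it Theorem D. ∎

## 5. Proof of Theorem B and its consequences

*Proof of Theorem B.* Take $\Gamma=\sum q_\rho\Gamma_\rho$ as in Proposition 2.1, and a rational number $u$ with $1<u<1.1$. By Theorem C,
$$\Theta=\sum_\rho\frac{uq_\rho}{u_\rho}\Theta_\rho\equiv\mu\psi,\qquad \mu=\frac u2+O(1/m).$$
By (1.1),
$$\Xi_0=\Theta+\sum_S\Big((1-\mu)\frac{k(m-k)}{m-1}-1\Big)\Delta_S\equiv\kappa.$$

For large $m$ we have $1-\mu>0.45$. The coefficients in the sum are then positive for $k\ge3$. They exceed $k/5$ for $5\le k\le m/2$: by concavity it suffices to check the two endpoints.

In size $2$, Theorem C gives lower bounds for the multiplicities of $\Xi_0$. As $m\to\infty$, these tend to
$$1+u\quad(e=1),\qquad 1+u\Gamma\quad(e=2),\qquad 1-\frac{u(5-32\Gamma)}{27}\quad(e=3).$$
The first exceeds $2$, and the second exceeds $1$ by (2.2). Since $\Gamma>-\frac18$ when $e=3$, the third exceeds $\frac23$ once $u$ is close enough to $1$.

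Fix such a $u$. For all large $m$, the divisor $\Xi_0$ is effective and invariant, and satisfies the multiplicity bounds of Theorem D strictly. So $\Xi=\lambda\Xi_0$ satisfies all the hypotheses of Theorem D for rational $\lambda<1$ close to $1$. ∎

*Proof of Theorem A.* The Coxeter number of $S_d$ is $d$, so Theorem B gives the first assertion. A simply branched cover has monodromy $S_d$, and hence has no intermediate covers. By the Castelnuovo–Severi inequality, it is the only degree $d$ map from its source to $\mathbb P^1$, up to $PGL_2$, when $g>(d-1)^2$. In that range, $\mathcal H_{g,d}$ is birational to the $d$-gonal locus. ∎

*Proof of Corollary 1.2.* An étale double cover of a simply branched pentagonal curve has monodromy in the signed permutation group $W(B_5)$. The local monodromies are reflections of $W(D_5)$, and they generate $W(D_5)$ exactly when the double cover is connected.

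Since $W(B_5)=W(D_5)\times\{\pm1\}$, conjugacy under the two groups agrees. By uniqueness of the pencil, the moduli space is birational to $\mathcal H_{2g+8}(W(D_5))$ for $g>16$. As $D_5$ has Coxeter number $8$, Theorem B applies. ∎
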